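\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\CA{{\mathcal A}}
\def\CD{{\mathcal D}}
\def\CE{{\mathcal E}}
\def\CG{{\mathcal G}}
\def\CL{{\mathcal L}}
\def\CM{{\mathcal M}}
\def\co{\operatorname{co}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Intertwining operator and maximal function]
{Positive intertwining operator and maximal function for the
Opdam--Cherednik transform}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cherednik operators, intertwining operator, hypergeometric
functions, majorization, maximal function, summability}
\subjclass[2020]{33C67, 42B25, 43A32}

\begin{abstract}
For every crystallographic root system and every nonnegative multiplicity
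function, we prove that the operator intertwining the Cherednik operators
with the partial derivatives is positive. Thus Opdam's hypergeometric
function is, in its spectral parameter, the Laplace transform of a positive
measure. We find the support of this measure, show that it is absolutely
continuous, and deduce the majorization inequality for the Heckman--Opdam
functions. Combining positivity with the ergodic theorem, we also prove
that the heat maximal function is of weak type $(1,1)$, which gives almost
everywhere summability on $L^1$.
\end{abstract}

\maketitle

\section{Introduction}

Harish-Chandra's integral formula exhibits a spherical function on a
noncompact symmetric space as an average of exponentials of the spectral
parameter. Heckman and Opdam extended the spherical functions to arbitrary
root multiplicities $\kappa\ge0$, and Opdam \cite{O} introduced their
nonsymmetric counterparts $G_\lambda$, the joint eigenfunctions of the
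Cherednik operators. There is still an intertwining operator $V$ with
$$
   G_\lambda(x)=V\big(e^{\ip{\lambda}{\cdot}}\big)(x),
$$
but for general $\kappa$ there is no group to average over. It has been a
basic question of the theory whether $V$ is nevertheless positive; see
\cite{A17} for background.

For the rational Dunkl operators the answer is yes, by a theorem of
R\"osler \cite{R99}. Thangavelu and Xu \cite{TX} built an $L^p$ theory of
the Dunkl transform on this fact. Their idea is that positivity can stand
in for explicit formulas. It makes the generalized translation order
preserving on radial functions, so that an averaging operator can be
dominated by time averages of a Markov semigroup, and the ergodic theorem
then gives the maximal inequality.

Our aim is to prove that $V$ is positive in the trigonometric setting, and
to carry the method of \cite{TX} over to it. The main result is the formula
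\begin{equation}\label{eq:main}
  G_\lambda(x)=\int_{\co(Wx)}e^{\ip{\lambda+\rho}{y}}\,d\nu_x(y),
  \qquad \lambda\in\CC^d,\quad x\in\RR^d,
\end{equation}
where $\nu_x$ is a probability measure on the convex hull of the Weyl group
orbit of $x$. It holds for all root systems, reduced or not, and all
$\kappa\ge0$.

Formula \eqref{eq:main} was known in rank one \cite{GT,AAS}. Its
symmetrized version was known for symmetric spaces and for root systems of
type $A$ \cite{Saw}. R\"osler and Voit \cite{RV} used a positivity property
of the trigonometric polynomials to reprove the rational theorem. Assertions
of positivity in greater generality occur in work of Trim\`eche subsequent
to \cite{Tr}. We are not aware of an accepted proof, and we make no use of
those assertions.

Our proof is short, and it has two forerunners. The restriction of the
eigenvalue equations to rays was used by Opdam \cite{O} for growth
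estimates, and by Schapira \cite{Sch} to show that $G_\lambda>0$ for real
$\lambda$. In the rational setting, Jiang, Jing, Liu and Wang \cite{JJLW}
recently realized R\"osler's measures by Markov chains of reflections and
proved their absolute continuity, after a partial result of Langen
\cite{L}. We use a chain of the same kind, with jump rates that depend on
the position.

The notation and the known facts that we need are collected in Section 2.
Section 3 contains the proof of \eqref{eq:main}, the description of
$\nu_x$, and some consequences. Among these is the majorization inequality
conjectured by McSwiggen and Novak \cite{MN}, for every root system.

In Section 4 we study the heat semigroup. For short times it is compared
with the Dunkl heat semigroup, where the radial translation formula used in
\cite{TX} is available. For long times we use the spectral gap furnished by
the positive function $G_0$.

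In Section 5 we prove that the heat maximal function is of weak type
$(1,1)$ and derive almost everywhere summability. On symmetric spaces the
maximal inequality is due to Anker \cite{A92}. The proof given here needs
no group structure and no asymptotics of the heat kernel.

\section{Preliminaries}

Let $R$ be a crystallographic root system spanning $\RR^d$, not necessarily
reduced. Let $R_+$ be a positive subsystem, $\sigma_\alpha$ the reflection
in $\alpha^\perp$, and $W$ the Weyl group. Fix a $W$-invariant function
$\alpha\mapsto\kappa_\alpha\ge0$ on $R$ and put
$$
 \rho=\frac12\sum_{\alpha\in R_+}\kappa_\alpha\alpha,\qquad
 N=d+2\sum_{\alpha\in R_+}\kappa_\alpha .
$$
Note that $\rho\ne0$ unless $\kappa\equiv0$. The word \emph{invariant}
always refers to $W$. We use the two invariant weights
$$
 \delta(x)=\prod_{\alpha\in R_+}
     \Big|2\sinh\frac{\ip{\alpha}{x}}2\Big|^{2\kappa_\alpha},\qquad
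 \omega(x)=\prod_{\alpha\in R_+}|\ip{\alpha}{x}|^{2\kappa_\alpha}.
$$
We write $\|\cdot\|_p$ for the norm of $L^p(\delta)=L^p(\RR^d,\delta\,dx)$,
and $\delta(S)=\int_S\delta\,dx$.

The Cherednik operators are
$$
 \CD_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R_+}\kappa_\alpha
 \ip{\alpha}{\xi}\frac{f(x)-f(\sigma_\alpha x)}{1-e^{-\ip{\alpha}{x}}}
 -\ip{\rho}{\xi}f(x),\qquad \xi\in\RR^d .
$$
They commute, and they preserve $C^\infty(\RR^d)$ and $C_c^\infty(\RR^d)$.
The next proposition is taken from \cite{O} for (1) and (2), from \cite{Tr}
for (3), and from \cite{Sch} for (4).

\begin{prop}\label{prop:known}
\begin{enumerate}
\item For each $\lambda\in\CC^d$ there is a unique analytic function
$G_\lambda$ on $\RR^d$ such that $G_\lambda(0)=1$ and
$\CD_\xi G_\lambda=\ip{\lambda}{\xi}G_\lambda$ for all $\xi$.
\item The Heckman--Opdam function
$F_\lambda(x)=|W|^{-1}\sum_{w\in W}G_\lambda(wx)$ is invariant in $\lambda$.
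\item There is a continuous linear operator $V$ on $C^\infty(\RR^d)$ with
$\CD_\xi V=V\partial_\xi$ and $Vf(0)=f(0)$. It maps
$e^{\ip{\lambda}{\cdot}}$ to $G_\lambda$.
\item For an orthonormal basis $(e_j)$, the operator
$\CL=\sum_j\CD_{e_j}^2-|\rho|^2$ is given by
$$
 \CL f(x)=\Delta f(x)+\ip{\nabla\log\delta(x)}{\nabla f(x)}
 -\sum_{\alpha\in R_+}\kappa_\alpha|\alpha|^2\,
 \frac{f(x)-f(\sigma_\alpha x)}{4\sinh^2(\ip{\alpha}{x}/2)} .
$$
In particular $\CL$ commutes with $W$.
\end{enumerate}
\end{prop}

Up to conventions of sign, the Opdam--Cherednik transform is
$\widehat f(\xi)=\int fG_{i\xi}\,\delta\,dx$. It turns $-\CL$ into
multiplication by $|\xi|^2+|\rho|^2$.

We also need the rational theory. The Dunkl operators are obtained from
$\CD_\xi$ by replacing $1-e^{-\ip{\alpha}{x}}$ with $\ip{\alpha}{x}$ and
omitting $\rho$. We write $\Delta_\kappa$ for their Laplacian and $E(x,y)$
for the Dunkl kernel. On smooth invariant functions,
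$\Delta_\kappa=\Delta+\ip{\nabla\log\omega}{\nabla}$. The following facts
are from \cite{R98,R99}.

\begin{prop}\label{prop:rat}
\begin{enumerate}
\item $E(x,y)=\int e^{\ip{\eta}{y}}d\nu^0_x(\eta)$, where $\nu_x^0$ is a
probability measure on $\co(Wx)$.
\item $\Delta_\kappa$ is essentially self-adjoint on $C_c^\infty(\RR^d)$
in $L^2(\omega)$, and $H_t=e^{t\Delta_\kappa}$ has the kernel
$$
  h_t(x,y)=c_\kappa t^{-N/2}e^{-(|x|^2+|y|^2)/4t}E(x,y/2t)
$$
with respect to $\omega\,dx$, where $c_\kappa>0$.
\end{enumerate}
\end{prop}

\section{The intertwining operator}

\subsection{Positivity}

Fix $x\in\RR^d$. For $t>0$ and $s\neq0$ let
$$
   q(t,s)=\frac{s}{1-e^{-ts}} .
$$
This number is positive for both signs of $s$, which is the fact on which
the proof rests. For a function $\varphi$ on the finite set $Wx$ define
$$
 Q_t\varphi(z)=\sum_{\alpha\in R_+,\ \ip{\alpha}{z}\ne0}
 \kappa_\alpha\,q(t,\ip{\alpha}{z})\big(\varphi(\sigma_\alpha z)-\varphi(z)\big).
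$$
Then $Q_t$ is a Markov generator on $Wx$. The function $v/(1-e^{-v})$ is
continuous and positive on $\RR$, so there are constants $0<c<C$, depending
on $x$, such that
\begin{equation}\label{eq:rates}
   c/t\le q(t,\ip{\alpha}{z})\le C/t,\qquad 0<t\le1,\quad z\in Wx,\quad
   \ip{\alpha}{z}\neq0 .
\end{equation}

\begin{lem}\label{lem:ray}
The function $u(t,z)=G_\lambda(tz)$, $t>0$, $z\in Wx$, satisfies
\begin{equation}\label{eq:ray}
  \partial_tu(t,z)=\ip{\lambda+\rho}{z}\,u(t,z)+Q_tu(t,\cdot)(z).
\end{equation}
\end{lem}

\begin{proof}
Evaluate $\CD_zG_\lambda=\ip{\lambda}{z}G_\lambda$ at the point $tz$. The
derivative term is $\partial_tu(t,z)$. A root with $\ip{\alpha}{z}=0$
contributes nothing. Any other root contributes
$\kappa_\alpha q(t,\ip{\alpha}{z})(u(t,z)-u(t,\sigma_\alpha z))$.
Rearranging gives \eqref{eq:ray}.
\end{proof}

Let $(Z_t)_{0<t\le1}$ be the Markov chain on $Wx$ that starts from $Z_1=x$
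and is run \emph{downward} in $t$ with generator $Q_t$. By
\eqref{eq:rates}, it makes finitely many jumps in each interval
$[\varepsilon,1]$. Define
$$
   Y=\int_0^1Z_t\,dt,
$$
and let $\nu_x$ be the law of $Y$. Clearly $Y\in\co(Wx)$.

\begin{thm}\label{thm:pos}
For every $x\in\RR^d$ and $\lambda\in\CC^d$, formula \eqref{eq:main} holds
with this measure $\nu_x$, and it determines $\nu_x$ uniquely. Moreover
\begin{equation}\label{eq:V}
  Vf(x)=\int_{\co(Wx)}f(y)\,e^{\ip{\rho}{y}}\,d\nu_x(y),\qquad
  f\in C^\infty(\RR^d).
\end{equation}
In particular, $f\ge0$ implies $Vf\ge0$.
\end{thm}

\begin{proof}
Let $0<\varepsilon<1$. On $[\varepsilon,1]$ the jump rates are bounded and
continuous. By Dynkin's formula, the process
$$
   u(s,Z_s)-\int_s^1(Q_t-\partial_t)u(t,Z_t)\,dt
$$
is a martingale as $s$ decreases from $1$ to $\varepsilon$. By
\eqref{eq:ray}, the integrand equals $-\ip{\lambda+\rho}{Z_t}u(t,Z_t)$.
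The product rule therefore shows that
$$
   u(s,Z_s)\exp\Big(\int_s^1\ip{\lambda+\rho}{Z_t}\,dt\Big)
$$
is a bounded martingale. Comparing its expectations at $s=1$ and
$s=\varepsilon$, we obtain
$$
  G_\lambda(x)=\EE\Big[G_\lambda(\varepsilon Z_\varepsilon)
  \exp\Big(\int_\varepsilon^1\ip{\lambda+\rho}{Z_t}\,dt\Big)\Big].
$$
We have $|Z_t|=|x|$ for all $t$. Hence, as $\varepsilon\to0$, the first
factor tends uniformly to $G_\lambda(0)=1$, and the second tends uniformly
to $e^{\ip{\lambda+\rho}{Y}}$. This proves \eqref{eq:main}.

Taking $\lambda=-\rho+i\xi$ shows that $G_{-\rho+i\xi}(x)$ is the
characteristic function of $\nu_x$, which gives uniqueness. For fixed $x$,
both sides of \eqref{eq:V} are compactly supported distributions applied to
$f$. They agree on all exponentials, so they are equal.
\end{proof}

By L\'evy's continuity theorem, $x\mapsto\nu_x$ is weakly continuous. If
$q(t,s)$ is replaced by $1/t$ and $\rho$ by $0$, the same proof gives
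Proposition \ref{prop:rat}(1).

The hypothesis $\kappa\ge0$ entered only through the existence of
$G_\lambda$ and the sign of the total rate of each jump. If both $\alpha$
and $2\alpha$ are roots and $s=\ip{\alpha}{z}$, that rate is
$$
  \frac{s}{1-e^{-2ts}}\big(\kappa_\alpha(1+e^{-ts})+2\kappa_{2\alpha}\big).
$$
So in type $BC$, formula \eqref{eq:main} remains true for negative
$\kappa_{2\alpha}$, provided that $\kappa_\alpha+2\kappa_{2\alpha}\ge0$,
the other multiplicities are nonnegative, and $G_\lambda$ exists.

\subsection{Support and absolute continuity}

The following is the trigonometric counterpart of the description of
R\"osler's measures in \cite{JJLW}.

\begin{thm}\label{thm:ac}
Suppose that $\kappa_\alpha>0$ for all $\alpha$. Then the support of
$\nu_x$ is $\co(Wx)$, and $\nu_x$ is absolutely continuous with respect to
Lebesgue measure on the affine hull of $Wx$. This hull is $\RR^d$ when $x$
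is regular.
\end{thm}

\begin{proof}
We may assume $x\ne0$. By a walk we mean a finite sequence of points of
$Wx$ in which consecutive points are distinct and are related by a
reflection. From any point of $Wx$ there is a walk that visits the whole
orbit.

Fix $\varepsilon>0$ and a walk $z_0=x,z_1,\dots,z_n$. Consider the event
$S$ that the chain follows exactly this walk on $[\varepsilon,1]$. It has
positive probability. Given $S$, the jump times have a positive density on
the simplex $1>t_1>\dots>t_n>\varepsilon$. By the Markov property they are
independent of $Y_\varepsilon=\int_0^\varepsilon Z_t\,dt$. On $S$ we have
\begin{equation}\label{eq:Y}
   Y=x-\varepsilon z_n+\sum_{i=1}^nt_i(z_i-z_{i-1})+Y_\varepsilon .
\end{equation}

Let $y=\sum_{z\in Wx}p_zz$ be a convex combination with all $p_z>0$. Choose
a walk visiting the whole orbit, and jump times for which the total time
spent at $z$ is $(1-\varepsilon)p_z$. For jump times close to these,
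$|Y-y|<3\varepsilon|x|$. Thus $y$ lies in the support of $\nu_x$. Such
points $y$ are dense in $\co(Wx)$, which proves the first assertion.

If the walk visits the whole orbit, then the vectors $z_i-z_{i-1}$ span the
direction of the affine hull of $Wx$. By \eqref{eq:Y}, the law of $Y$ given
$S$ is then absolutely continuous on that hull. It remains to see that
countably many events $S$ of this kind exhaust the probability space. On
$[2^{-j-1},2^{-j}]$, all the nonzero rates are comparable to $2^j$, by
\eqref{eq:rates}. Hence, whatever the state at time $2^{-j}$, the chain
visits the whole orbit during this interval with probability at least some
$p>0$ that does not depend on $j$. By the Markov property, it almost surely
does so for some $j$.

Finally, if $x$ is regular, then $x-\sigma_\alpha x$ is a nonzero multiple
of $\alpha$ for every $\alpha$, and the roots span $\RR^d$.
\end{proof}

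\subsection{Majorization and the Abel transform}

For $\lambda,\mu\in\RR^d$, one says that $\lambda$ majorizes $\mu$ if
$\mu\in\co(W\lambda)$. McSwiggen and Novak \cite{MN} conjectured that this
relation is characterized by the pointwise inequality $F_\mu\le F_\lambda$,
and they proved that the inequality implies majorization. We obtain the
other implication.

\begin{thm}\label{thm:maj}
For every $x\in\RR^d$, the functions $\lambda\mapsto G_\lambda(x)$ and
$\lambda\mapsto F_\lambda(x)$ are positive and logarithmically convex on
$\RR^d$. If $\mu\in\co(W\lambda)$, then
$$
   F_\mu(x)\le F_\lambda(x).
$$
The inequality is strict if all $\kappa_\alpha$ are positive, $x$ is
regular and $\mu\notin W\lambda$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:pos}, both functions are Laplace transforms of nonzero
positive measures. The Hessian of the logarithm of such a transform is the
covariance matrix of the exponentially tilted measure, so it is positive
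semidefinite. If $\mu=\sum_wp_w\,w\lambda$ is a convex combination, then by
Proposition \ref{prop:known}(2),
$$
  \log F_\mu(x)\le\sum_wp_w\log F_{w\lambda}(x)=\log F_\lambda(x).
$$
Under the additional hypotheses the measure has a density, by Theorem
\ref{thm:ac}. The covariance matrix is then positive definite, and the
convex combination involves at least two distinct points.
\end{proof}

The Abel transform $\CA$ is the transpose of $V$, that is,
$\int g\,\CA f=\int f\,Vg\,\delta\,dx$ for $g\in C_c^\infty(\RR^d)$.
Positivity and conservation of mass extend it to $L^1$, just as they extend
the translation of radial functions in \cite{TX}.

\begin{cor}
Suppose that $\kappa_\alpha>0$ for all $\alpha$. Then $\CA$ is a positive
contraction from $L^1(\delta)$ to $L^1(\RR^d,e^{-\ip{\rho}{y}}dy)$, and
$$
  \int_{\RR^d}\CA f(y)\,e^{-\ip{\rho}{y}}dy=\int_{\RR^d}f\,\delta\,dx .
$$
\end{cor}

\begin{proof}
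By \eqref{eq:V}, $e^{-\ip{\rho}{\cdot}}\CA f$ is the measure
$\int f(x)\,\nu_x\,\delta(x)\,dx$. Each $\nu_x$ is a probability measure,
and for almost every $x$ it is absolutely continuous.
\end{proof}

\section{The heat semigroup}

For real $f\in C_c^\infty(\RR^d)$, integration by parts gives
$$
 \CE(f,f):=-\int f\,\CL f\,\delta\,dx=\int\Big(|\nabla f|^2+
 \sum_{\alpha\in R_+}\kappa_\alpha|\alpha|^2
 \frac{(f(x)-f(\sigma_\alpha x))^2}{8\sinh^2(\ip{\alpha}{x}/2)}\Big)\delta\,dx .
$$
This form is closable, since it comes from a symmetric operator, and it is
Markovian. Its closure is therefore a Dirichlet form
\cite[Theorem 3.1.1]{FOT}. We keep the letter $\CL$ for the associated
self-adjoint operator. The heat semigroup $P_t=e^{t\CL}$, studied in
\cite{Sch}, preserves positivity and commutes with $W$. It is a contraction
on every $L^p(\delta)$, and it is strongly continuous for $p<\infty$.

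Averaging over $W$ shows that the invariant functions in $C_c^\infty$ are a
form core for the restriction of $\CL$ to invariant functions. The same is
true for $\Delta_\kappa$.

\subsection{Short times}

Let $J=(\delta/\omega)^{1/2}$. This function is smooth and invariant, and
$J\ge1$. Multiplication by $J$ is a unitary map from $L^2(\delta)$ onto
$L^2(\omega)$.

\begin{lem}\label{lem:comp}
There is a constant $B$, depending only on $R$ and $\kappa$, such that for
all $t>0$ and all invariant nonnegative $g\in L^2(\delta)$,
\begin{equation}\label{eq:comp}
   e^{-Bt}H_t(Jg)\le J\,P_tg\le e^{Bt}H_t(Jg).
\end{equation}
\end{lem}

\begin{proof}
We have $\nabla\log\delta=\nabla\log\omega+2\nabla\log J$. So for invariant
$g\in C_c^\infty$ the product rule gives
$$
   J\,\CL g=(\Delta_\kappa-b)(Jg),\qquad b=\Delta_\kappa J/J .
$$
We claim that $b$ is bounded. Write
$$
  \psi(x)=\log J(x)=\sum_{\alpha\in R_+}\kappa_\alpha\,\theta(\ip{\alpha}{x}),
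  \qquad \theta(s)=\log\frac{\sinh(s/2)}{s/2}.
$$
Then
$$
  b=\Delta\psi+|\nabla\psi|^2+2\sum_{\alpha\in R_+}\kappa_\alpha
  \frac{\partial_\alpha\psi}{\ip{\alpha}{x}} .
$$
The functions $\theta'$ and $\theta''$ are bounded, and hence so are the
gradient and the Hessian of $\psi$. By invariance, $\partial_\alpha\psi$
vanishes on $\alpha^\perp$. The mean value theorem then gives
$|\partial_\alpha\psi(x)|\le C|\ip{\alpha}{x}|$, and the claim follows.

Let $B=\|b\|_\infty$. Multiplication by $J$ maps the invariant functions in
$C_c^\infty$ onto themselves, and they are a form core for both operators.
Consequently $JP_tg=e^{t(\Delta_\kappa-b)}(Jg)$ for all invariant
$g\in L^2(\delta)$. By the Trotter product formula, this is the limit of
$(H_{t/n}e^{-tb/n})^n(Jg)$. Since $H_t$ preserves positivity and
$|b|\le B$, we obtain \eqref{eq:comp}.
\end{proof}

\begin{prop}\label{prop:harnack}
Let $A=2^{N/2}e^{3B}$, and let $g\in L^2(\delta)$ be invariant and
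nonnegative. Then
\begin{align}
  P_tg&\le\frac At\int_t^{2t}P_sg\,ds, && 0<t\le1,\label{eq:short}\\
  P_tg&\le A\int_t^{t+1}P_sg\,ds, && t\ge1.\label{eq:long}
\end{align}
\end{prop}

\begin{proof}
By Proposition \ref{prop:rat},
\begin{equation}\label{eq:radial}
  t^{N/2}h_t(x,y)=c_\kappa\int
  \exp\Big(-\frac{|x|^2+|y|^2-2\ip{\eta}{y}}{4t}\Big)\,d\nu_x^0(\eta).
\end{equation}
This is the formula for the translation of a radial function, applied to a
Gaussian. Since $|\eta|\le|x|$, the numerator in the exponent is
nonnegative. Hence \eqref{eq:radial} is nondecreasing in $t$, and
$h_t\le2^{N/2}h_s$ for $t\le s\le2t$. If also $t\le1$, two applications of
\eqref{eq:comp} give
$$
  JP_tg\le e^{Bt}2^{N/2}H_s(Jg)\le e^{B(t+s)}2^{N/2}JP_sg\le A\,JP_sg .
$$
Averaging over $s\in[t,2t]$ proves \eqref{eq:short}. To get
\eqref{eq:long}, apply \eqref{eq:short} at time $1$ to $P_{t-1}g$.
\end{proof}

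For a function $f$ put $f^\natural(x)=\sum_{w\in W}|f(wx)|$. This function
is invariant, $\|f^\natural\|_1=|W|\,\|f\|_1$, and
\begin{equation}\label{eq:sym}
   |P_tf|\le P_tf^\natural .
\end{equation}
By \eqref{eq:radial} we have $h_t\le c_\kappa t^{-N/2}$. Together with
\eqref{eq:comp}, \eqref{eq:sym} and $J\ge1$, this gives
\begin{equation}\label{eq:ultra}
  \|P_tf\|_\infty\le c_\kappa|W|\,e^{Bt}t^{-N/2}\|f\|_1 .
\end{equation}

\subsection{Long times}

Suppose that $\kappa\not\equiv0$. The measure $\delta\,dx$ then grows
exponentially, and the ergodic averages do not control the right side of
\eqref{eq:long}. We use the Green operator
$$
   \CG g=\int_0^\infty P_sg\,ds
$$
instead. Green functions were used in a similar way on hyperbolic spaces by
Li and Lohou\'e \cite{LL}. The truncation in the next proof is the
classical capacitary argument.

\begin{prop}\label{prop:green}
Let $g\in L^1(\delta)\cap L^2(\delta)$ be invariant and nonnegative. Then
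$$
   \delta(\{\CG g>a\})\le\frac{\|g\|_1}{|\rho|^2a},\qquad a>0 .
$$
\end{prop}

\begin{proof}
By Theorem \ref{thm:pos}, the smooth invariant function $F_0$ is positive.
By Proposition \ref{prop:known}, $\CL F_0=-|\rho|^2F_0$. Write a real
invariant $f\in C_c^\infty$ as $f=F_0\varphi$. Then
$$
 |\nabla f|^2=F_0^2|\nabla\varphi|^2+\ip{\nabla F_0}{\nabla(F_0\varphi^2)},
$$
and integration by parts gives
\begin{equation}\label{eq:gap}
   \CE(f,f)\ge-\int F_0\varphi^2\,\CL F_0\,\delta\,dx=|\rho|^2\|f\|_2^2 .
\end{equation}
This extends to all invariant functions in the form domain. It follows that
$u=\CG g$ converges in $L^2(\delta)$, lies in the domain of $\CL$, and
satisfies $-\CL u=g$.

The function $v=\min(u,a)$ is invariant and lies in the form domain. On the
set where $u-v\neq0$ we have $v=a\ge P_tv$. Hence
$$
  \CE(v,u-v)=\lim_{t\to0}\frac1t\int(v-P_tv)(u-v)\,\delta\,dx\ge0 .
$$
Using \eqref{eq:gap}, we conclude that
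$$
  |\rho|^2a^2\,\delta(\{u>a\})\le|\rho|^2\|v\|_2^2\le\CE(v,v)\le\CE(u,v)
  =\int gv\,\delta\,dx\le a\|g\|_1. \qedhere
$$
\end{proof}

\section{Maximal function and almost everywhere summability}

Let $f\in L^p(\delta)$ with $1\le p<\infty$. By \eqref{eq:ultra} and
interpolation, $P_t$ maps $L^p(\delta)$ into $L^\infty$, so $t\mapsto P_tf$
is continuous from $(0,\infty)$ into $L^\infty$. We choose representatives
for which $P_tf(x)$ is continuous in $t$ for almost every $x$, and define
$$
   P_*f(x)=\sup_{t>0}|P_tf(x)| .
$$
The supremum can be restricted to rational $t$, and we take this as the
definition when $p=\infty$.

\begin{thm}\label{thm:max}
For every $R$ and every $\kappa\ge0$, there is a constant $C$ such that
$$
   \delta(\{P_*f>a\})\le\frac Ca\|f\|_1,\qquad f\in L^1(\delta),\quad a>0 .
$$
Moreover, $P_*$ is bounded on $L^p(\delta)$ for $1<p\le\infty$.
\end{thm}

\begin{proof}
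The case $\kappa\equiv0$ is classical, so we assume $\rho\ne0$. By
positivity and monotone convergence, it is enough to consider nonnegative
$f\in L^1(\delta)\cap L^2(\delta)$. Let $g=f^\natural$ and
$$
   \CM g=\sup_{T>0}\frac1T\int_0^TP_sg\,ds .
$$
By \eqref{eq:sym} and Proposition \ref{prop:harnack},
$$
   P_*f\le A\max(2\CM g,\CG g)\qquad\text{almost everywhere.}
$$
The semigroup $P_t$ is contractive on $L^1$ and on $L^\infty$. The
Hopf--Dunford--Schwartz theorem \cite[p.~48]{St} therefore gives
$\delta(\{\CM g>a\})\le2\|g\|_1/a$. Combining this with Proposition
\ref{prop:green}, we obtain the weak type inequality with
$$
   C=|W|\,A\,\big(4+|\rho|^{-2}\big).
$$
The bound on $L^\infty$ is clear, and the Marcinkiewicz interpolation
theorem gives the other values of $p$.
\end{proof}

Let $m$ be a finite complex measure on $(0,\infty)$ with total mass one,
and let $\Phi(r)=\int e^{-rs}dm(s)$. The $\Phi$-means of the inverse
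Opdam--Cherednik transform have the multiplier
$\Phi(\varepsilon(|\xi|^2+|\rho|^2))$. They are given by
$$
   T_\varepsilon f=\int_0^\infty P_{\varepsilon s}f\,dm(s).
$$
Examples are the Gauss means $\Phi(r)=e^{-r}$, the Abel means
$\Phi(r)=e^{-\sqrt r}$, and the Bessel means $\Phi(r)=(1+r)^{-\beta}$ with
$\beta>0$.

\begin{cor}
If $f\in L^p(\delta)$ and $1\le p<\infty$, then $T_\varepsilon f\to f$ as
$\varepsilon\to0$, in $L^p(\delta)$ and almost everywhere.
\end{cor}

\begin{proof}
Convergence in norm follows from the strong continuity of $P_t$ and
dominated convergence. If $f\in C_c^\infty$, then
$\|P_tf-f\|_\infty\le t\|\CL f\|_\infty$. Since $C_c^\infty$ is dense in
$L^p(\delta)$, Theorem \ref{thm:max} shows that $P_tf\to f$ almost
everywhere for all $f\in L^p(\delta)$. At a point where this limit holds
and $P_*f$ is finite, dominated convergence with respect to $|m|$ gives
$T_\varepsilon f(x)\to f(x)$.
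\end{proof}

One part of the rational theory is still missing here. We do not know
whether there is a trigonometric analogue of \eqref{eq:radial} that would
make the translates of compactly supported radial kernels nonnegative.

\end{document}
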